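\documentclass[reqno,11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\real}{real}
\DeclareMathOperator{\rat}{rat}

\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{theorem*}{Theorem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{para}[theorem]{}

\title{Intersection complexes inside Chow motives of a single weight}
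\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Call a Chow motive over a base homogeneous if its realization lies in a single perverse degree. We prove, with no conjectural input, that the intersection complex of any closed subvariety of complex affine space is a direct summand of the realization of a homogeneous Chow motive. Over a subfield of $\C$, we show that each cohomology group of a smooth projective variety is exactly the fixed part of a family of homogeneous Chow motives. It follows that S.~Morel's $t$-structures have motivic generators for every weight profile, and that Andr\'e's category of motives is generated by a semisimple Tannakian category whose morphisms are algebraic cycles.
\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

\subsection{}
Complexes of mixed sheaves carry two notions of weight. The first is the weight of a complex in the sense of \cite{BBD}. It lifts to the category $DM(S)$ of constructible motivic sheaves \cite{Heb,Bon}, and the objects of weight zero are the Chow motives over $S$. The second, due to S.~Morel \cite{Mor}, records the weights of the perverse cohomology sheaves regardless of their degree. Its truncation functors produce the intersection complex. On the realization of a Chow motive they are the perverse truncations, so to lift them one must separate the degrees of a Chow motive.

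Vaish \cite{Vai} lifted Morel's truncations for the weight profiles $\mathrm{Id}$ and $\mathrm{Id}+1$, and for one further profile on threefolds. This gave a motivic intersection complex in dimension three. His construction has two inputs. One is a supply of Chow motives with cohomology in a single degree, which generate the $t$-structures. The other is a vanishing statement in motivic cohomology. The generators come from Murre's projectors \cite{Mur}, which exist in degrees $0$ and $1$, in the dual degrees, and for surfaces. For a general threefold, already the K\"unneth projector onto $H^3$ is not known to be algebraic.

We show that generators nevertheless exist in all degrees and all dimensions. They are found on auxiliary varieties, and finite groups suffice to cut them out.

\subsection{}
For a Chow motive $M$ over $S$, let $H^j(M)$ be the $j$-th perverse cohomology of its Hodge realization. This is a pure Hodge module of weight $j$. We call $M$ \emph{homogeneous of weight $m$} if $H^j(M)=0$ for $j\ne m$. A homogeneous motive is thus pure for both notions of weight. Over a field we prove:

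\begin{theorem*}[See \ref{thm:field}]
Let $Y$ be smooth and projective over a field $k\subset\C$, and let $i\in\Z$. There is a family $(E_b)_{b\in B}$ of homogeneous Chow motives of weight $i$, parametrized by a dense open subset $B$ of a projective space, whose monodromy invariant cohomology is exactly $H^i(Y)$. For each $b\in B(k)$, the Andr\'e motive $H^i(Y)$ is a direct summand of the Andr\'e motive of $E_b$.
\end{theorem*}

The main result is a version over a base:

\begin{theorem*}[See \ref{thm:affine}, \ref{thm:IC}]
Let $M$ be a Chow motive over $\A^N_\C$ and let $i\in\Z$. There is a homogeneous Chow motive $E$ of weight $i$ over $\A^N_\C$ such that $H^i(M)$ is a direct summand of $H^i(E)$.

In particular, for an irreducible closed subvariety $X\subset\A^N_\C$ of any dimension, $IC_X$ is a direct summand of a pure Hodge module which is, up to a shift, the entire realization of a Chow motive.
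\end{theorem*}

The statement holds over all of $\A^N$, including the singular locus of $X$. The motive of a resolution of $X$ is homogeneous only if the resolution is semismall, and most singularities have no such resolution.

\subsection{}
We draw two further consequences.

\begin{theorem*}\leavevmode
\begin{itemize}
\item (See \ref{cor:generators}) Let $X$ be a complex variety and $D$ any weight profile. On complexes of geometric origin, each half of Morel's $t$-structure for $D$ is generated by the realizations of motives that it contains.
\item (See \ref{thm:tannaka}) Over $k\subset\C$ there is a full subcategory $\cT$ of Grothendieck's homological motives which is semisimple and Tannakian, on which homological and numerical equivalence agree, and such that every Andr\'e motive is a direct summand of the image of an object of $\cT$.
\end{itemize}
\end{theorem*}

\subsection{}
Corti and Hanamura \cite{CH} decompose all relative Chow motives into homogeneous pieces, assuming the conjectures of Grothendieck and Murre. Unconditional motivic intersection complexes are known for varieties with semismall resolutions \cite{dCM1}, for Baily--Borel compactifications and other situations of abelian type \cite{Wil}, and for threefolds \cite{Vai}. In the last case Rastogi and Vaish \cite{RV} have shown that the object is a Chow motive. For arbitrary varieties, de Cataldo and Migliorini \cite{dCM2} prove that the projectors of the decomposition theorem are motivated, which enlarges the class of allowed correspondences.

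The closest general statement that stays within algebraic geometry is Beilinson's basic lemma \cite{Bei}, which underlies Nori's theory. It produces motives with cohomology in one degree, but these are mixed, and they contain the groups of interest only as subquotients. The theorems above can be read as a basic lemma for pure motives.

\subsection{}
Our results fall short of constructing the motivic intersection complex or Morel's truncation functors. The motive $E$ is not canonical, its realization in general has other summands, and we do not know how to split these off by an algebraic correspondence. Even for a hyperplane section, the known way of separating fixed from variable cohomology at the level of Chow motives assumes the Lefschetz standard conjecture and finite-dimensionality \cite{LNP}. We also prove no new vanishing of motivic cohomology.

\subsection{}
The proof rests on two observations. The first is that the \emph{lowest} non-zero cohomology group of a motive cut out by a finite group is easy to place in a homogeneous motive. One intersects with invariant ample divisors until that group lies in the middle degree. The weak Lefschetz theorem shows that nothing lies below it, and the hard Lefschetz theorem then shows that nothing lies above it.

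The second is that any cohomology group can be made the lowest one, up to a factor of rank one. Suppose the lowest group has even degree and rank $r$. Then the $(r+1)$-st exterior power cannot take all of its factors from that group. So it begins with the determinant of the lowest group, tensored with the next group. A suitable Schur functor skips several groups at once.

Over a base, the second observation needs a tensor product which preserves purity and perversity, and for which every object has finite rank. We use convolution on an abelian variety, after twisting by a Kummer sheaf with non-trivial monodromy along the whole boundary.

Several ingredients are borrowed. Invariant complete intersections go back to Godeaux and Serre. The recovery of a cohomology group as the fixed part of a family of hyperplane sections is the principle behind Deligne's gcd theorem \cite[4.5]{Del80}. The calculus of Schur functors is that of \cite{Del02}. The convolution formalism is due to Kr\"amer and Weissauer \cite{KW}, and the use of a generic Kummer twist follows Gabber and Loeser \cite{GL}.

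\subsection*{Outline}
Section \ref{sec:prelim} recalls relative Chow motives (\S\ref{sec:chow}) and proves the two observations (\S\ref{sec:cut}, \S\ref{sec:schur}). Section \ref{sec:main} constructs homogeneous motives over a field (\S\ref{sec:field}), over an abelian variety (\S\ref{sec:abelian}) and over affine space (\S\ref{sec:affine}). Section \ref{sec:app} contains the applications.

\subsection*{Notation}
The base field $k$ is a subfield of $\C$. In \S\S\ref{sec:abelian}--\ref{sec:profiles} we take $k=\C$. Varieties are quasi-projective and need not be connected. Motives have rational coefficients. The intersection complex $IC_X$ is normalized to be perverse, so it is a pure Hodge module of weight $\dim X$.

\section{Preliminaries}\label{sec:prelim}

\subsection{Chow motives over a base}\label{sec:chow}

\begin{para}
A \emph{Chow motive} over a variety $S$ is a direct summand of a finite sum of objects $f_*1_Y(r)[2r]$ of $DM(S)$, with $Y$ smooth and $f:Y\to S$ projective. These objects generate $DM(S)$ as a thick subcategory \cite{Heb,Bon}.

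There is a realization functor
\[
\real:DM(S)\longrightarrow D^bMHM(S_\C)
\]
which commutes with the six operations \cite{Tub}. We write $H^j$ for cohomology with respect to the standard $t$-structure on $D^bMHM$, and $H^j(M)=H^j(\real M)$. The underlying perverse sheaf of a Hodge module $P$ is denoted $\rat P$.
\end{para}

\begin{para}\label{facts}
We use the following results of \cite{Sai88,Sai90} and \cite[4.1]{BBD}. All pure Hodge modules are understood to be polarizable.
\begin{enumerate}
\item (Semisimplicity) Pure Hodge modules form a semisimple category, and their underlying perverse sheaves are semisimple.
\item (Decomposition) Let $P$ be pure of weight $w$ and $f$ projective. Then $f_*P\cong\bigoplus_jH^j(f_*P)[-j]$, and $H^j(f_*P)$ is pure of weight $w+j$.
\item (Hard Lefschetz) In the same situation, a relatively ample class $\eta$ gives isomorphisms $\eta^j:H^{-j}(f_*P)\to H^j(f_*P)(j)$ for $j\ge0$.
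\item (Artin vanishing) If $u$ is an affine morphism, then $u_!$ is left $t$-exact and $u_*$ is right $t$-exact. If $u$ is also quasi-finite, both are $t$-exact. This holds for arbitrary perverse sheaves.
\end{enumerate}
In particular, for a Chow motive $M$ we have $\real M\cong\bigoplus_j H^j(M)[-j]$, with $H^j(M)$ pure of weight $j$.
\end{para}

\begin{definition}
A Chow motive $M$ is \emph{homogeneous of weight $m$} if $H^j(M)=0$ for all $j\ne m$. In that case $M(r)[2r]$ is homogeneous of weight $m-2r$.
\end{definition}

\begin{para}\label{coefficients}
Let $F$ be a number field. We will use motives and Hodge modules equipped with an action of $F$. The tensor product over $F$ of two such objects is the summand of their tensor product over $\Q$ given by the factor $F$ of $F\otimes_\Q F$.

Suppose that $f:Y\to S$ is projective with $Y$ smooth, that a finite group $G$ acts on $Y$ over $S$, and that $e\in F[G]$ is an idempotent. We put
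\[
M(Y,e):=e\,(f_*1_Y\otimes_\Q F).
\]
This is a Chow motive over $S$ with an action of $F$.
\end{para}

\subsection{Invariant hyperplane sections}\label{sec:cut}

\begin{proposition}\label{prop:cut}
In the situation of \ref{coefficients}, let $Y$ have pure dimension $n$. Suppose that $M=M(Y,e)$ has non-zero realization, and let $m$ be the least integer with $H^m(M)\ne0$. Then $m\le n$, and there is a smooth $G$-stable closed subvariety $Z\subset Y$ of pure dimension $m$ such that:
\begin{enumerate}
\item $M(Z,e)$ is homogeneous of weight $m$;
\item restriction $H^m(M)\to H^m(M(Z,e))$ is a split injection.
\end{enumerate}
\end{proposition}

\begin{proof}
The quotient $Y/G$ is projective over $S$. Embedding it in $\PP^c\times S$ gives a $G$-invariant morphism $\phi:Y\to\PP^c$ such that $(\phi,f)$ is finite. The class $\eta=\phi^*c_1(\mathcal O(1))$ is relatively ample and commutes with $e$. Hard Lefschetz therefore gives
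\[
H^{n-j}(M)\cong H^{n+j}(M)(j)\qquad(j\ge0).
\]
Hence $m\le n$. If $m=n$, it also follows that $M$ is homogeneous, and we take $Z=Y$.

Suppose $m<n$. Let $Y_1$ be the inverse image under $\phi$ of a general hyperplane. It is $G$-stable, and by Bertini's theorem it is empty or smooth of pure dimension $n-1$. The morphism $u:Y\setminus Y_1\to S$ is affine, and $\Q[n]$ is perverse on its source. So $H^j(u_!1)=0$ for $j<n$. By the localization sequence, the restriction map
\[
H^j(M)\longrightarrow H^j(M(Y_1,e))
\]
is bijective for $j\le n-2$ and injective for $j=n-1$. Since $m\le n-1$, the least non-zero degree of $M(Y_1,e)$ is again $m$, and restriction is injective in that degree. We conclude by induction on $n-m$. The injection splits by semisimplicity.
\end{proof}

\subsection{Schur functors}\label{sec:schur}

\begin{para}\label{schurfacts}
Let $\cC$ be a pseudo-abelian $\Q$-linear symmetric monoidal category. For a partition $\lambda$ of $n$, choose a primitive idempotent $e_\lambda\in\Q[\mathfrak S_n]$ of type $\lambda$, and put $S_\lambda V=e_\lambda V^{\otimes n}$. With $c^\lambda_{\nu\kappa}$ the Littlewood--Richardson coefficients, one has \cite[\S1]{Del02}
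\[
S_\nu V\otimes S_\kappa V\cong\bigoplus_\lambda(S_\lambda V)^{\oplus c^\lambda_{\nu\kappa}},
\qquad
S_\lambda(V\oplus W)\cong\bigoplus_{\nu,\kappa}(S_\nu V\otimes S_\kappa W)^{\oplus c^\lambda_{\nu\kappa}}.
\]
In particular, if $\kappa\supset\mu$, then $S_\kappa V$ is a summand of $S_\mu V\otimes V^{\otimes(|\kappa|-|\mu|)}$.

We say that $V$ has \emph{rank $r$} if $\Lambda^{r+1}V=0$ and $\det V:=\Lambda^rV$ is invertible. Then $S_\nu V=0$ whenever $\nu$ has more than $r$ rows. Moreover $S_{(a^r)}V\cong(\det V)^{\otimes a}$, where $(a^r)$ is the rectangle with $r$ rows of length $a$. Indeed, this rectangle occurs once in $(\Lambda^r)^{\otimes a}$, and every other partition occurring there has more than $r$ rows.

We write finitely supported graded objects of $\cC$ as $V=\bigoplus_jV_j[-j]$, and use the Koszul sign rule. Thus $S_\nu(V_j[-j])$ lies in degree $j|\nu|$. It equals $S_\nu V_j$ for $j$ even and $S_{\nu'}V_j$ for $j$ odd, where $\nu'$ is the transposed partition.
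\end{para}

\begin{lemma}\label{lem:bottom}
Let $V=\bigoplus_jV_j[-j]$ and $i\in\Z$. Put $J=\{j<i\mid V_j\ne0\}$, and assume that $V_j$ has rank $r_j$ for each $j\in J$. There are a partition $\lambda$ and even integers $a_j>0$, for $j\in J$, with the following property. Put
\[
m=i+\sum_{j\in J}a_jr_jj.
\]
Then $S_\lambda V$ vanishes in degrees less than $m$, and
\[
(S_\lambda V)_m\cong V_i\otimes\bigotimes_{j\in J}(\det V_j)^{\otimes a_j}.
\]
\end{lemma}

\begin{proof}
We use induction on $\#J$. If $J$ is empty, take $\lambda=(1)$. Otherwise let $j=\min J$ and $r=r_j$, and write $V=V_j[-j]\oplus W$, with $W$ in degrees at least $j+1$. Let $\mu$ and $m'$ be the partition and the integer obtained by induction for $W$.

Suppose that $j$ is even. Choose an even integer $a\ge\mu_1$, and let $\lambda$ consist of $r$ rows of length $a$ followed by the rows of $\mu$. Consider a non-zero term
\[
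S_\nu(V_j[-j])\otimes S_\kappa W,\qquad c^\lambda_{\nu\kappa}\ne0,
\]
in the expansion of $S_\lambda V$. The partition $\nu$ is contained in $\lambda$ and has at most $r$ rows, so $\nu\subset(a^r)$. Write $|\nu|=ar-t$ with $t\ge0$. Then $|\kappa|=|\mu|+t$.

The functor $S_\nu$ is a summand of a tensor product of $r$ symmetric powers. By Pieri's rule, $\lambda$ is therefore obtained from $\kappa$ by adding $r$ horizontal strips. It follows that $\kappa_s\ge\lambda_{s+r}=\mu_s$ for all $s$, that is, $\kappa\supset\mu$. So $S_\kappa W$ is a summand of $S_\mu W\otimes W^{\otimes t}$, and our term lies in degrees at least
\[
j(ar-t)+m'+t(j+1)=arj+m'+t.
\]
If $t=0$, then $\nu=(a^r)$ and $\kappa=\mu$. In this case $c^\lambda_{\nu\kappa}=1$, since the skew diagram $\lambda/\nu$ is the diagram of $\mu$. The corresponding term is $(\det V_j)^{\otimes a}[-arj]\otimes S_\mu W$. This proves the claim with $a_j=a$.

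If $j$ is odd, choose an even integer $a\ge\mu'_1$, and let $\lambda$ consist of $r$ columns of length $a$ followed by the columns of $\mu$. Since $c^{\lambda'}_{\nu'\kappa'}=c^\lambda_{\nu\kappa}$, the same argument applies with rows and columns exchanged.
\end{proof}

\section{Construction of homogeneous motives}\label{sec:main}

\subsection{Over a field}\label{sec:field}

Andr\'e's motives over $k$ form a semisimple Tannakian category with exact faithful Hodge and $\ell$-adic realizations \cite{And}. A Chow motive $M$ over $k$ defines a graded object $\bigoplus_jH^j(M)[-j]$ of this category, and this assignment is symmetric monoidal for the Koszul sign rule.

\begin{theorem}\label{thm:field}
Let $Y$ be smooth and projective over $k$, and let $i\in\Z$. There are a dense open subset $B$ of a projective space over $k$, a smooth projective morphism $\mathcal Z\to B$ with an action of a symmetric group $\mathfrak S_n$, an idempotent $e\in\Q[\mathfrak S_n]$ and an integer $r$ with the following properties. For $b\in B(k)$ put $E_b=M(\mathcal Z_b,e)(r)[2r]$. Then:
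\begin{enumerate}
\item $E_b$ is homogeneous of weight $i$;
\item there is a split injection of Andr\'e motives $H^i(Y)\to H^i(E_b)$;
\item in Betti cohomology, its image is the space of $\pi_1(B(\C),b)$-invariants.
\end{enumerate}
\end{theorem}

\begin{proof}
We may assume $H^i(Y)\ne0$. Apply \ref{lem:bottom} to $V_j=H^j(Y)$, and let $n=|\lambda|$ and $e=e_\lambda$. Hard Lefschetz and Poincar\'e duality give an isomorphism of Andr\'e motives $H^j(Y)\cong H^j(Y)^\vee(-j)$. Hence $(\det H^j(Y))^{\otimes2}\cong\Q(-jr_j)$. Since the $a_j$ are even, $r=(m-i)/2$ is an integer, and the motive $M=M(Y^n,e)$ satisfies
\[
H^j(M)=0\quad(j<m),\qquad H^m(M)\cong H^i(Y)(-r).
\]
Write $Y^n$ as the disjoint union of its pure-dimensional parts, which are $\mathfrak S_n$-stable, and discard those $T$ for which $H^m(M(T,e))=0$. For each remaining part, $m$ is the least non-zero degree of $M(T,e)$, so \ref{prop:cut} applies.

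If $\dim T=m$, then $M(T,e)$ is homogeneous and we use the constant family $T$. If $\dim T>m$, stop the induction in \ref{prop:cut} one step before the end. This gives a smooth invariant $T'\subset T$ of dimension $m+1$ such that restriction $H^j(M(T,e))\to H^j(M(T',e))$ is bijective for $j\le m$.

Let $Z'$ be the disjoint union of these $T'$, and choose a finite invariant morphism $\phi:Z'\to\PP^c$. Let $B\subset\check\PP^c$ be a dense open set of hyperplanes transverse to $\phi$. Define $\mathcal Z\to B$ to be the family of the corresponding sections of $Z'$, together with the constant families above.

Statements (1) and (2) follow from the last step of the proof of \ref{prop:cut}, because restriction is a morphism of Andr\'e motives. For (3) we may ignore the constant families. The universal hyperplane section $\overline{\mathcal Z}\subset Z'\times\check\PP^c$ is a projective bundle over $Z'$, and so it is a smooth compactification of $\mathcal Z$. By the global invariant cycle theorem \cite[4.1.1]{Del71}, the invariants in $H^m(\mathcal Z_b)$ form the image of $H^m(\overline{\mathcal Z})$. This is the image of $H^m(Z')$, since the hyperplane class of $\check\PP^c$ vanishes on $\mathcal Z_b$. Now apply $e$.
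\end{proof}

\begin{example}
Let $Y$ be a geometrically connected threefold with $b_1=0$, and take $i=3$. The cohomology of $\Lambda^{b_2+2}h(Y)$ begins in degree $2b_2+3$, with $\det H^2(Y)\otimes H^3(Y)$. Let $Z\subset Y^{b_2+2}$ be a general symmetric complete intersection of dimension $2b_2+3$. By \ref{prop:cut}, the part of $H^*(Z)$ on which the symmetric group acts by the sign character lies in the middle degree, and it contains that tensor product.
\end{example}

\subsection{Over an abelian variety}\label{sec:abelian}

\begin{para}\label{convolution}
Let $A$ be a complex abelian variety and $F\subset\C$ a number field. In this subsection all Hodge modules carry an action of $F$, and we put $P_\C=\rat P\otimes_F\C$. The functor $P\mapsto P_\C$ is exact and faithful.

Let $s:A\times A\to A$ be the addition. The convolution $K*L=s_*(K\boxtimes_FL)$ is a symmetric monoidal structure on complexes of Hodge modules; see \cite{MSS} for the symmetry of external products. Each character $\chi:\pi_1(A)\to\C^\times$ defines a local system $L_\chi$ of rank one. We use the following facts from \cite[Proposition 4.1, Corollary 4.2, Proposition 10.1]{KW}.
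\begin{enumerate}
\item The functor $K\mapsto H^*(A,K\otimes L_\chi)$ is symmetric monoidal, from constructible complexes with convolution to graded vector spaces. Its Euler characteristic does not depend on $\chi$.
\item A simple perverse sheaf of Euler characteristic $0$ has the form $L_\varphi\otimes q^*Q[\dim A']$, where $q:A\to A/A'$ is the quotient by a non-zero abelian subvariety and $Q$ is perverse.
\item A simple perverse sheaf of Euler characteristic $1$ is a skyscraper sheaf of rank one.
\end{enumerate}
\end{para}

\begin{lemma}\label{lem:detect}
If $Q$ is a non-zero semisimple perverse sheaf of $\C$-vector spaces on $A$, then $H^*(A,Q\otimes L_\chi)\ne0$ for some $\chi$.
\end{lemma}

\begin{proof}
We may assume that $Q$ is simple, and we use induction on $\dim A$. There is nothing to prove if the Euler characteristic is non-zero. Otherwise $Q=L_\varphi\otimes q^*Q'[\dim A']$ as in \ref{convolution}(2), and $Q'$ is simple. Choose $\chi'$ with $H^*(A/A',Q'\otimes L_{\chi'})\ne0$. The constant sheaf is a summand of $Rq_*\C$, so by the projection formula $\chi=\varphi^{-1}\cdot q^*\chi'$ works.
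\end{proof}

\begin{definition}
Let $\cC(A)$ be the category of finite direct sums $P$ of pure Hodge modules on $A$ such that
\[
H^q(A,P_\C\otimes L_\chi)=0\qquad\text{for all }q\ne0\text{ and \emph{all} characters }\chi.
\]
\end{definition}

\begin{proposition}\label{prop:tensor}
The category $\cC(A)$ contains the unit and is stable under direct summands and convolution. Every non-zero object $P$ has finite rank in the sense of \ref{schurfacts}, and $\det P$ is supported at one point, with stalk of dimension one over $F$.
\end{proposition}

\begin{proof}
The assertions on the unit and on summands are clear. Let $P,Q\in\cC(A)$ be pure. By \ref{convolution}(1), all twisted cohomology of $P*Q$ lies in degree $0$. It remains to see that $P*Q$ is a Hodge module. Let $j\ne0$ and $T=H^j(P*Q)_\C$. By decomposition and hard Lefschetz for $s$, both $T[-j]$ and $T[j]$ are summands of $(P*Q)_\C$. Thus $H^q(A,T\otimes L_\chi)$ vanishes for $q\ne-j$, and also for $q\ne j$. So it vanishes for all $q$ and $\chi$, and $T=0$ by \ref{lem:detect}.

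Now let $P\in\cC(A)$ be non-zero, and let $r$ be the Euler characteristic of $P_\C$. For every $\chi$ and $n$, the space
\[
H^0(A,(\Lambda^nP)_\C\otimes L_\chi)=\Lambda^nH^0(A,P_\C\otimes L_\chi)
\]
has dimension $\binom rn$. Hence $\Lambda^{r+1}P=0$ by \ref{lem:detect}, and $(\Lambda^rP)_\C$ has Euler characteristic $1$. Each simple summand of the latter has twisted cohomology in degree $0$ only, so its Euler characteristic is positive by \ref{lem:detect}. Therefore $(\Lambda^rP)_\C$ is simple. By \ref{convolution}(3) it is a skyscraper of rank one, and in particular $\Lambda^rP$ is invertible.
\end{proof}

\begin{proposition}\label{prop:abelian}
Let $M=M(Y,e)$ be as in \ref{coefficients}, with $S=A$ and $Y$ of pure dimension. Suppose that $H^j(M)\in\cC(A)$ for all $j$. Then for each $i$ there is a homogeneous Chow motive $E$ of weight $i$ over $A$, with an action of $F$, such that $H^i(M)$ is an $F$-linear direct summand of $H^i(E)$.
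\end{proposition}

\begin{proof}
We may assume $H^i(M)\ne0$. By \ref{prop:tensor} we can apply \ref{lem:bottom} in $\cC(A)$ to $V_j=H^j(M)$. Let $n=|\lambda|$.

Regard $Y^n$ as a variety over $A$ by $(y_1,\dots,y_n)\mapsto\sum_l f(y_l)$. The group $G^n\rtimes\mathfrak S_n$ acts on it over $A$. The idempotents $e^{\otimes n}$ and $e_\lambda$ commute, so $e'=e^{\otimes n}e_\lambda$ is an idempotent. By the K\"unneth formula, the realization of $M'=M(Y^n,e')$ is $S_\lambda(\real M)$, formed with respect to convolution. Hence $H^j(M')=0$ for $j<m$, and
\[
H^m(M')\cong H^i(M)*\Delta,
\]
where $\Delta$ is the convolution product of the objects $(\det V_j)^{*a_j}$, $j\in J$. By \ref{prop:cut}, this Hodge module is a summand of $H^m(E_1)$ for a homogeneous Chow motive $E_1$ of weight $m$ with an action of $F$.

It remains to remove $\Delta$. By \ref{prop:tensor}, it is supported at a point $x\in A$, and its stalk is a Hodge structure $H$ of weight $m-i$ and of dimension one over $F$. Writing $t_x$ for translation by $x$, we have
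\[
H^i(M)*\Delta=t_{x*}H^i(M)\otimes_FH.
\]
Since $n-1=\sum_j a_jr_j$, the complex $\Delta[i-m]$ is a summand of $(\real M)^{*(n-1)}$. Taking cohomology on $A$, we see that $H$ is a summand of $H^{m-i}(Y^{n-1})\otimes F$. By \ref{thm:field}, it is then a summand of $H^{m-i}(E_0)\otimes F$ for a homogeneous Chow motive $E_0$ of weight $m-i$ over $\C$. So the trivial Hodge structure $F$ is a summand of $H\otimes_\Q H^{m-i}(E_0)^\vee$. The motive
\[
E=(t_{-x})_*E_1\otimes E_0^\vee
\]
is a homogeneous Chow motive of weight $i$, and it has the required property.
\end{proof}

\subsection{Over affine space}\label{sec:affine}

\begin{para}\label{U}
Fix an elliptic curve $C$ and a point $t\in C$ of order two. Let $u$ be a rational function on $C$ with divisor $2[t]-2[0]$. For $N\ge1$ put
\[
A=C^N,\qquad U=(C\setminus\{0,t\})^N,
\]
and let $j:U\to A$ be the inclusion. Both $U$ and $j$ are affine. The pullbacks $u_1,\dots,u_N$ of $u$ along the projections are units on $U$.
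\end{para}

\begin{lemma}\label{lem:twist}
Let $f:Y\to U$ be projective, with $Y$ smooth and connected. There are a cyclotomic field $F$, an $F$-local system $\cL$ of rank one and finite order on $U$, and a motive $M=M(Y_2,e)$ over $A$, with $Y_2$ of pure dimension, such that for all $i$
\[
H^i(M)\in\cC(A)\qquad\text{and}\qquad j^*H^i(M)\cong H^i(f_*1_Y)\otimes_\Q\cL .
\]
\end{lemma}

\begin{proof}
Choose a smooth projective compactification $j':Y\to\overline Y$ such that $f$ extends to $\bar f:\overline Y\to A$ and $D=\overline Y\setminus Y$ is a simple normal crossing divisor. Since $f$ is proper, $\bar f^{-1}(U)=Y$.

\emph{The local system.} Each component $D_s$ of $D$ is mapped to $0$ or $t$ by some projection $A\to C$. So the vector $(\ord_{D_s}u_l)_l\in\Z^N$ is non-zero. We can therefore choose a monomial $w$ in the $u_l$ with $\ord_{D_s}w\ne0$ for every $s$. Let $p$ be a prime dividing none of these orders, and let $F=\Q(\mu_p)$. The equation $z^p=w$ defines a $\mu_p$-torsor over $U$. Let $\cL$ be the summand of the direct image of $F$ on which $\mu_p$ acts by the tautological character.

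The monodromy of $f^*\cL$ around each $D_s$ is non-trivial. A non-trivial local system of rank one on a product of punctured discs and discs has no cohomology. Hence
\[
j'_!f^*\cL\cong Rj'_*f^*\cL .
\]

\emph{The motive.} By Kawamata's covering theorem \cite[Theorem 1-1-1]{KMM}, there is a finite Galois cover $Y_1\to\overline Y$, with $Y_1$ smooth and projective, on which the pullback of $\frac1pD$ is an integral divisor. Let $\Gamma$ be its Galois group. The divisor of $w$ on $Y_1$ is divisible by $p$. So the normalization $Y_2$ of $Y_1$ in $\C(Y_1)[z]/(z^p-w)$ is \'etale over $Y_1$, and hence smooth.

The group $G=\Gamma\times\mu_p$ acts on $Y_2$, with quotient map $\pi:Y_2\to\overline Y$. Let $e\in F[G]$ be the idempotent of the character which is trivial on $\Gamma$ and tautological on $\mu_p$. Then $e\,\pi_*F$ is the tautological eigensheaf of the cyclic cover $Y_2/\Gamma\to\overline Y$. Over $Y$, this cover is the torsor $z^p=w$. It is totally ramified over the generic points of $D$, and therefore over all of $D$, since the fixed locus of $\mu_p$ is closed. Thus $e\,\pi_*F=j'_!f^*\cL$.

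Put $M=M(Y_2,e)$, a motive over $A$. The formula for $j^*H^i(M)$ follows from the projection formula. The complex $K$ underlying $\real M$ is
\[
K=R\bar f_*j'_!f^*\cL\cong R\bar f_*Rj'_*f^*\cL,
\]
so $j_!j^*K\cong K\cong Rj_*j^*K$. Both $j_!$ and $Rj_*$ are $t$-exact, so the same isomorphisms hold for $P=H^i(M)_\C$. For every character $\chi$ we obtain
\[
H^q_c(U,j^*(P\otimes L_\chi))\cong H^q(A,P\otimes L_\chi)\cong H^q(U,j^*(P\otimes L_\chi)).
\]
By Artin vanishing, the first group is zero for $q<0$ and the last is zero for $q>0$. Hence $H^i(M)\in\cC(A)$.
\end{proof}

\begin{theorem}\label{thm:affine}
Let $M$ be a Chow motive over $\A^N_\C$ and let $i\in\Z$. There is a homogeneous Chow motive $E$ of weight $i$ over $\A^N_\C$ such that the Hodge module $H^i(M)$ is a direct summand of $H^i(E)$.
\end{theorem}

\begin{proof}
The assertion, taken for all $i$, passes to direct sums, direct summands and twists $M(r)[2r]$. So we may assume $M=g_*1_X$, with $X$ smooth and connected and $g$ projective. By \ref{thm:field} we may assume $N\ge1$.

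Choose a finite surjective morphism $C\setminus\{0,t\}\to\A^1$, and let $\rho:U\to\A^N$ be its $N$-th power. Let $Y$ be a projective resolution of an irreducible component of $X\times_{\A^N}U$ which dominates $X$, and let $f:Y\to U$ be the projection. The morphism $Y\to X$ is projective, surjective and generically finite, between smooth varieties. By the trace map, the constant Hodge module on $X$ is a summand of the direct image of the one on $Y$. Since $\rho_*$ is $t$-exact, $H^i(M)$ is a summand of $\rho_*H^i(f_*1_Y)$.

By \ref{lem:twist} and \ref{prop:abelian}, there is a homogeneous Chow motive $E'$ of weight $i$ over $A$ such that $H^i(f_*1_Y)\otimes\cL$ is a summand of $H^i(j^*E')$. Let $q:U'\to U$ be a finite \'etale cover which trivializes $\cL$. Then $q^*H^i(f_*1_Y)$ is a summand of $H^i(q^*j^*E')$, and so $H^i(f_*1_Y)$ is a summand of $H^i(q_*q^*j^*E')$. \'Etale pullbacks and finite direct images preserve Chow motives and are $t$-exact on realizations. Hence
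\[
E=\rho_*q_*q^*j^*E'
\]
is a homogeneous Chow motive of weight $i$ with the required property.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{Intersection complexes}

\begin{theorem}\label{thm:IC}
Let $X\subset\A^N_\C$ be an irreducible closed subvariety of dimension $d$.
\begin{enumerate}
\item There is a Chow motive $E$ over $\A^N$ with $\real E\cong(IC_X\oplus Q)[-d]$, where $Q$ is a pure Hodge module of weight $d$.
\item There is a constructible motive $E_X\in DM(X)$ whose Betti realization is a perverse sheaf having $\rat IC_X$ as a direct summand.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f:Y\to X\subset\A^N$ be a projective resolution. By the decomposition theorem, $IC_X$ is a summand of $H^d(f_*1_Y)$. So (1) follows from \ref{thm:affine}.

For (2), let $g$ be a regular function on a variety $S$, and let $\iota:S_0\to S$ be its zero locus. Ayoub's nearby cycle functor $\Psi_g$ preserves constructible motives and receives a natural map from $\iota^*$ \cite[\S3.5]{Ayo07}. Its Betti realization is the classical nearby cycle functor \cite[\S4]{Ayo10}. Put
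\[
\Phi_g(M)=\mathrm{Cone}(\iota^*M\to\Psi_gM)[-1]\in DM(S_0).
\]
On Betti realizations this is the vanishing cycle functor, normalized to be $t$-exact for the perverse $t$-structure. It is the identity on complexes supported on $S_0$, because their nearby cycles vanish. Choose equations $g_1,\dots,g_c$ for $X$. Then $E_X=\Phi_{g_c}\cdots\Phi_{g_1}(E[d])$ has the required properties.
\end{proof}

\subsection{Generators for Morel's $t$-structures}\label{sec:profiles}

\begin{para}
Let $X$ be a complex variety. A \emph{weight profile} is a function $D:\{0,\dots,\dim X\}\to\Z$ with $D(s)\le D(s+1)\le D(s)+1$. Nair and Vaish \cite{NV} attach to it a $t$-structure $({}^wD^{\le D},{}^wD^{>D})$ on $D^bMHM(X)$, whose two halves are thick subcategories.

A complex $K$ lies in ${}^wD^{\le D}$ if, for every stratum $\iota:S\to X$ of a sufficiently fine stratification into smooth connected strata, all $H^j(\iota^*K)$ have weights at most $D(\dim S)$. It lies in ${}^wD^{>D}$ if all $H^j(\iota^!K)$ have weights greater than $D(\dim S)$.

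Let $D^{geo}(X)$ be the thick subcategory of $D^bMHM(X)$ generated by the realizations of the objects of $DM(X)$.
\end{para}

\begin{corollary}\label{cor:generators}
For every weight profile $D$, the category $D^{geo}(X)\cap{}^wD^{\le D}$ is generated, as a thick subcategory, by those of its objects which are realizations of constructible motives. The same holds for $D^{geo}(X)\cap{}^wD^{>D}$.
\end{corollary}

\begin{proof}
Let $K\in D^{geo}(X)\cap{}^wD^{\le D}$. We use Noetherian induction on the closure of the support of $K$. Let $\iota:S\to X$ be a smooth connected open subset of this closure, of dimension $s$. We will shrink $S$ freely. The cone of $\iota_!\iota^*K\to K$ lies in the same category and has smaller support. So it suffices to treat $\iota_!P$ for each of the finitely many simple constituents $P$ of the $H^j(\iota^*K)$. We may assume that each $P$ is smooth, of weight $w\le D(s)$.

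Since Chow motives generate $DM(S)$, the module $P$ is a summand of $H^w(f_*1_Y(r)[2r])$ for some $r$ and some projective $f:Y\to S$ with $Y$ smooth. After shrinking $S$, there is a finite \'etale morphism $q$ from $S$ to an open subset of $\A^s$. Extend $qf$ to a projective morphism from a smooth variety to $\A^s$, and apply \ref{thm:affine}. Since $P$ is a summand of $q^*q_*P$, pulling back to $S$ gives a homogeneous Chow motive $E$ of weight $w$ over $S$ such that $P$ is a summand of $H^w(E)$. Shrink $S$ again so that $H^w(E)$ is smooth.

The restriction of $\real E$ to a smooth subvariety of codimension $c$ in $S$ is a shifted Hodge module of weight $w-c\le D(s-c)$. So $\real(\iota_!E)$ lies in ${}^wD^{\le D}$, and it has $\iota_!P[-w]$ as a summand. This proves the first assertion.

For the second, use the morphism $K\to\iota_*\iota^!K$ and the motives $\iota_*E$. Here $w>D(s)$, and the exceptional restriction to a smooth subvariety of codimension $c$ has weight $w+c>D(s-c)$.
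\end{proof}

\subsection{A Tannakian category of Grothendieck motives}

We return to an arbitrary subfield $k\subset\C$, and work with motives modulo homological equivalence.

\begin{definition}
A homological motive $E$ with cohomology in degree $m$ only is \emph{algebraically polarizable} if there is an isomorphism of homological motives $E\to E^\vee\otimes\mathbb L^{\otimes m}$ whose realization is a polarization of the Hodge structure $H^m(E)$. Here $\mathbb L$ is the Lefschetz motive. Let $\cT$ be the full subcategory of finite direct sums of such motives.
\end{definition}

\begin{theorem}\label{thm:tannaka}
After the usual change of signs in the commutativity constraint, $\cT$ is a semisimple neutral Tannakian category over $\Q$. Homological and numerical equivalence agree on it. Every Andr\'e motive over $k$ is a direct summand of the image of an object of $\cT$. In particular, Andr\'e's motivic Galois group is a closed subgroup of the pro-reductive group attached to $\cT$.
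\end{theorem}

\begin{proof}
The first two assertions follow from a classical argument, which we recall. The category $\cT$ is stable under direct sums, tensor products and duals, and there are no non-zero morphisms between objects of different degrees. A morphism $\alpha$ between algebraically polarized motives of the same degree has an adjoint $\alpha^\dagger$, which is again algebraic. If $\alpha\ne0$, the trace of $\alpha\alpha^\dagger$ on cohomology is positive. Hence $\alpha$ is not numerically trivial, and each algebra $\End(E)$ is semisimple.

If $\alpha$ is an idempotent, the orthogonal projector onto its image is a polynomial in $\alpha\alpha^\dagger$. So the image is again algebraically polarizable, and $\cT$ is pseudo-abelian. It is therefore abelian and semisimple \cite[Lemma 2]{Jan}. Its objects are graded by degree, so the change of signs is defined, and Betti cohomology is a fibre functor.

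Every Andr\'e motive is a summand of a finite sum of Tate twists of motives $H^i(Y)$. By \ref{thm:field} and its proof, a twist of $H^i(Y)$ is a summand of $H^m(M(Z,e_\lambda))$, where $Z$ has pure dimension $m$ and $M(Z,e_\lambda)$ is homogeneous of weight $m$. Let $\varepsilon\in\Q[\mathfrak S_n]$ be the central idempotent of type $\lambda$. Then $E=M(Z,\varepsilon)$ is a sum of copies of $M(Z,e_\lambda)$, so it is homogeneous.

The idempotent $\varepsilon$ is invariant under $\sigma\mapsto\sigma^{-1}$. So Poincar\'e duality on $Z$ restricts to an isomorphism $E\cong E^\vee\otimes\mathbb L^{\otimes m}$. An invariant ample class maps $H^m(E)$ to $H^{m+2}(E)=0$, so $H^m(E)$ consists of primitive classes. By the Hodge--Riemann relations, the duality is a polarization up to sign. Thus $E$ belongs to $\cT$, which proves the third assertion. The last one follows from \cite[Proposition 2.21(b)]{DM}.
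\end{proof}

\end{document}
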